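\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath}
\usepackage[breaklinks]{hyperref}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\cF}{\mathcal F}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Which powers of metric spaces embed into $L_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a separable metric space $(M,d)$ and $q\in[1,\infty)$, let $L_q(M)$ be the space of $M$-valued step functions with the $L_q$ metric. We prove that for every $p\in[2,\infty)$ the space $L_q(M)$ embeds coarsely into $L_p$ if and only if it embeds uniformly into $L_p$, if and only if $(M,d^{q/p})$ has a bi-Lipschitz embedding into $L_p$. The same holds for $\ell_q(X)$ when $X$ is a separable Banach space. We also find all the snowflakes of these spaces that embed into $L_p$. It follows that for $q\neq r$ the space $\ell_q(\ell_r)$ embeds coarsely or uniformly into $L_p$ exactly when
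$$
r\le 2\qquad\text{and}\qquad \frac qr\le \frac p2 .
$$
Thus $\ell_2(\ell_1)$ embeds only for $p\ge4$, which answers a question of Naor and Schechtman, and $\ell_2(\ell_3)$ embeds into no $L_p$. We show in addition that the $L_1$ distortion of the $n$-fold Pythagorean power of $M$ converges to the Euclidean distortion of $M$. The main tool is a stability theorem for reversible Markov chains: if two chains have comparable $p$-energies, then every $L_p$-valued function moves by comparable amounts when they are run for an exponential time.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,d)$ be a metric space, $q\in[1,\infty)$ and $n\in\N$. We write $\ell_q^n(M)$ for the set $M^n$ with the metric $(\sum_j d(x_j,y_j)^q)^{1/q}$. When $q=2$ this is the $n$-fold Pythagorean power of $M$. All the dilates of all these spaces can be collected into a single space. Fix $o\in M$ and let $L_q(M)$ consist of the step functions $x:(0,\infty)\to M$ that have finitely many steps and equal $o$ outside a bounded set, taken modulo null sets, with the metric
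$$
d(x,y)\eqdef\Big(\int_0^\infty d\big(x(t),y(t)\big)^q\,dt\Big)^{\frac1q}.
$$
We call $Z$ a \emph{$q$-power of $M$} if $Z=L_q(M)$, or if $M$ is a Banach space and $Z=\ell_q(M)$. In both cases $Z$ contains an isometric copy of every dilate of every $\ell_q^n(M)$.

Throughout, $L_p=L_p(0,1)$ and $d$ stands for the metric of the space at hand. For $\theta>0$, let $c_p(M,d^\theta)$ be the infimum of those $D$ for which some $f:M\to L_p$ satisfies
$$
\forall\,u,v\in M,\qquad d(u,v)^\theta\le\|f(u)-f(v)\|_p\le D\,d(u,v)^\theta .
$$
This makes sense even if $d^\theta$ is not a metric. We abbreviate $c_p(M)=c_p(M,d)$. Nondecreasing functions $\rho,\omega:(0,\infty)\to[0,\infty)$ are \emph{moduli} of a map $F:Z\to L_p$ if
$$
\rho\big(d(x,y)\big)\le\|F(x)-F(y)\|_p\le\omega\big(d(x,y)\big)
$$
for all distinct $x,y\in Z$. The map is a \emph{coarse embedding} if it has moduli with $\lim_{t\to\infty}\rho(t)=\infty$, and a \emph{uniform embedding} if it has moduli with $\rho>0$ and $\lim_{t\to0}\omega(t)=0$. The symbols $\lesssim$ and $\asymp$ hide positive constants that depend only on their subscripts. For $p\in[1,2]$ the spaces $L_p$ and $L_2$ embed into each other both coarsely and uniformly, so for such embeddings it suffices to treat targets with $p\ge2$.

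The Hilbertian case is well understood when the domain is a Banach space. By Aharoni, Maurey and Mityagin~\cite{AMM85} and Randrianarivony~\cite{Ran06}, a separable Banach space embeds uniformly, or coarsely, into $L_2$ if and only if it is isomorphic to a subspace of $L_0$. Kalton~\cite{Kal85} proved that $\ell_1(X)$ is isomorphic to a subspace of $L_0$ only if $X$ is isomorphic to a subspace of $L_1$, and that $\ell_2(\ell_1)$ is not isomorphic to a subspace of $L_0$. These results, which underlie the work~\cite{AKR18} on sketching, rest on the theory of positive definite functions on abelian groups. That theory is not available for $p>2$. There the obstructions come from individual inequalities, each designed for one family of test spaces, such as metric cotype~\cite{MN08}, the metric $X_p$ inequality~\cite{Nao16}, and the reverse Kwapie\'n--Sch\"utt inequality of Eskenazis and Gordin~\cite{EG26}.

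Naor and Schechtman~\cite{NS16} proved that $c_1(\ell_2^n(\F_2^n))\asymp\sqrt n$, where $\F_2^n$ is the Hamming cube. Their tool was a metric form of an inequality of Kwapie\'n and Sch\"utt~\cite{KS89}; see~\cite{LWZ26} for its noncommutative version. It also shows that $\ell_2(\ell_1)$ embeds neither coarsely nor uniformly into $L_2$. They observed that $\ell_2(\ell_1)$ does embed into $L_p$ for $p\ge4$, asked what happens for $2<p<4$~\cite[Question~3.2]{NS16}, and raised the same problem for general mixed norms. The following theorem gives an exact criterion for the powers of an arbitrary space.

\begin{theorem}\label{thm:main}
Let $p\in[2,\infty)$ and $q\in[1,\infty)$, and let $Z$ be a $q$-power of a separable metric space $M$. The following are equivalent.
\begin{enumerate}
\item $Z$ embeds coarsely into $L_p$.
\item $Z$ embeds uniformly into $L_p$.
\item $c_p(M,d^{q/p})<\infty$.
\end{enumerate}
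\end{theorem}

Given (3), one embeds $Z$ coordinate by coordinate, as in~\cite[Proposition~3.1]{NS16} or~\cite[Proposition~3.2]{DT26}. The content of Theorem~\ref{thm:main} is that whenever $Z$ embeds at all, however poor the moduli, it embeds in this way. For example, $L_2(M)$ embeds coarsely into Hilbert space if and only if $M$ has a bi-Lipschitz embedding into Hilbert space. When $q=p$ and $M$ is a Banach space, differentiation~\cite[Chapter~7]{BL00} turns (3) into a linear condition.

\begin{corollary}
Let $X$ be a separable Banach space and $p\in[2,\infty)$. Then $\ell_p(X)$ embeds coarsely or uniformly into $L_p$ if and only if $X$ is isomorphic to a subspace of $L_p$.
\end{corollary}

To iterate Theorem~\ref{thm:main} one has to know which snowflakes of a power embed into $L_p$. This too has a complete answer.

\begin{theorem}\label{thm:snow}
In the setting of Theorem~\ref{thm:main}, suppose that $M$ has at least two points. Then $c_p(Z,d^{q/p})=c_p(M,d^{q/p})$, and the following alternative holds.
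\begin{enumerate}
\item If $c_2(M,d^{q/2})<\infty$, then $c_p(Z,d^\theta)<\infty$ if and only if $\theta\le q/2$.
\item If $c_2(M,d^{q/2})=\infty$, then the moduli of any coarse or uniform embedding of $Z$ into $L_p$ satisfy
\begin{equation}\label{eq:moduli}
\sup_{t\ge1}\frac{\rho(t)}{t^{q/p}}<\infty\qquad\text{and}\qquad\int_1^\infty\frac{\omega(t)}{t^{q/p}}\,\frac{dt}t=\infty .
\end{equation}
In particular, $c_p(Z,d^\theta)=\infty$ for every $\theta\neq q/p$.
\end{enumerate}
\end{theorem}

We claim no priority for the case $M=\R$ of these theorems. It contains the nonembeddability of $\ell_q$ into $L_p$ for $q>p\ge2$, due to~\cite{AMM85,JR06,MN08}, and Naor's bound $\theta\le q/p$ for $2<q<p$~\cite{Nao16}. We also recall an announcement by Eskenazis and Naor concerning snowflakes of $L_p$ inside $L_p$.

Our last geometric result identifies the $\sqrt n$ in the theorem of Naor and Schechtman as the Euclidean distortion of the cube, and extends it to every metric space.

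\begin{theorem}\label{thm:pyth}
Every separable metric space $M$ satisfies
$$
\lim_{n\to\infty}c_p\big(\ell_2^n(M)\big)=c_2(M)\quad\text{if }1\le p\le2,\qquad\qquad
\lim_{n\to\infty}c_p\big(\ell_2^n(M)\big)\asymp_p c_2(M)\quad\text{if }2<p<\infty .
$$
\end{theorem}

Unlike~\cite{NS16}, Theorem~\ref{thm:pyth} does not say how many factors are needed to come close to the limit.

\subsection{Comparison of random walks}
A \emph{network} on a finite set $\Omega$ is a symmetric function $A:\Omega\times\Omega\to[0,\infty)$. Inner products and norms of functions on $\Omega$ are taken with respect to the uniform probability measure. Define
$$
L_Af(x)\eqdef\sum_{y\in\Omega}A(x,y)\big(f(x)-f(y)\big),\qquad
E_p(A,f)\eqdef\frac1{|\Omega|}\sum_{x,y\in\Omega}A(x,y)|f(x)-f(y)|^p .
$$
If $f$ takes values in $L_p$, the absolute value is replaced by the norm. Any inequality between sums of terms $E_p(\cdot,\cdot)$ passes from real-valued to $L_p$-valued functions by integration.

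The resolvent $R_A\eqdef(I+L_A)^{-1}$ is a symmetric stochastic matrix, so it is again a network. It is the transition matrix of the walk with jump rates $A$, run for an exponential time of mean one. Thus $E_p(A,f)$ measures how $f$ changes in single jumps, and $E_p(R_A,f)$ measures how far $f$ travels after arbitrarily many jumps. The following theorem drives all the results above.

\begin{theorem}\label{thm:stab}
Let $p\in[2,\infty)$ and $K\ge1$. Suppose that $A,B$ are networks on a finite set $\Omega$ with
\begin{equation}\label{eq:pcomp}
\forall\,h:\Omega\to\R,\qquad K^{-1}E_p(B,h)\le E_p(A,h)\le KE_p(B,h).
\end{equation}
Then every $f:\Omega\to L_p$ satisfies $E_p(R_A,f)\asymp_{p,K}E_p(R_B,f)$.
\end{theorem}

For $p=2$ this is linear algebra. Indeed, $E_2(A,h)=2\langle L_Ah,h\rangle$ and $E_2(R_A,f)=2\langle(I-R_A)f,f\rangle$. Inversion reverses the order of positive definite matrices, and $I-R_{KB}\le K(I-R_B)$. Hence
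\begin{equation}\label{eq:hilbert}
E_2(A,\cdot)\le KE_2(B,\cdot)\quad\Longrightarrow\quad E_2(R_A,\cdot)\le KE_2(R_B,\cdot).
\end{equation}
For $p>2$ the displacement of $f$ depends on how its quadratic variation accumulates along a path. The two walks need not commute or use the same edges, and their quadratic variations need not be comparable at any given point. We express the accumulated variation as a supremum over weights of small Dirichlet energy. We then apply the hypothesis to one Hilbert space-valued function that encodes both the weight and a smoothing of $f$.

Theorem~\ref{thm:stab} is used as follows. If $c_p(M,d^{q/p})$ is large, duality gives a Poincar\'e inequality for $L_p$ that $d^q$ badly violates. Its two sides define two walks on a finite subset of $M$, which we run in many coordinates. By the law of large numbers, one of the product walks typically travels much farther in $Z$ than the other. By Theorem~\ref{thm:stab}, their images in $L_p$ travel comparable distances.

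When $M$ is a cube and the Poincar\'e inequality is Enflo's comparison of diagonals with edges, the two walks use the two kinds of moves in the metric Kwapie\'n--Sch\"utt inequality of~\cite{NS16}. Poincar\'e inequalities were used in another way to study product metrics in~\cite{AJP10}. Our smoothing by the resolvent follows Ball~\cite{Bal92} and the smoothing and approximation scheme of~\cite{MN08}.

\subsection{Embeddings of mixed norm spaces into $L_p$}

\begin{theorem}\label{thm:mixed}
Let $p\in[2,\infty)$ and $q_1,\ldots,q_k\in[1,\infty)$, with $q_i\ne q_{i+1}$ for $i<k$. Put $q_{k+1}=2$. The space $\ell_{q_1}(\ell_{q_2}(\cdots(\ell_{q_k})\cdots))$ embeds coarsely into $L_p$ if and only if it embeds uniformly into $L_p$, if and only if
$$
q_2\le q_3\le\cdots\le q_{k+1}\qquad\text{and}\qquad \frac{q_1}{q_2}\le\frac p2 .
$$
\end{theorem}

So $\ell_2(\ell_1)$ embeds into $L_p$ only when $p\ge4$. Moreover, for every $\e\in(0,1)$ the uniformly convex lattices $\ell_2(\ell_{2+\e})$ and $\ell_{2-\e}(\ell_2(\ell_{2-\e}))$ embed coarsely or uniformly into no $L_p$ with $p<\infty$, although the first has type $2$ and the second has cotype $2$.

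\begin{proof}[Proof of Theorem~\ref{thm:mixed}]
For a separable Banach space $X$ put $\Sigma_p(X)=\{\sigma>0:\ c_p(X,d^{\sigma/p})<\infty\}$. By Theorem~\ref{thm:snow}, for every $p\ge2$,
\begin{align*}
q\in\Sigma_2(X)&\ \Longrightarrow\ \Sigma_p(\ell_q(X))=(0,qp/2],\\
q\notin\Sigma_2(X)&\ \Longrightarrow\ \Sigma_p(\ell_q(X))\subseteq\{q\}\ \text{ and }\ \Sigma_2(\ell_q(X))=\varnothing .
\end{align*}
Let $X_{k+1}=\R$ and $X_i=\ell_{q_i}(X_{i+1})$. By Schoenberg's theorem~\cite{Sch38} and the triangle inequality, $\Sigma_p(\R)=(0,p]=(0,q_{k+1}p/2]$. Downward induction on $i$ now shows that $\Sigma_p(X_i)=(0,q_ip/2]$ if $q_i\le\cdots\le q_{k+1}$, and that otherwise $\Sigma_p(X_i)\subseteq\{q_i\}$ and $\Sigma_2(X_i)=\varnothing$. By Theorem~\ref{thm:main}, $X_1$ embeds into $L_p$ if and only if $q_1\in\Sigma_p(X_2)$. Since $q_1\neq q_2$ when $k\ge2$, this is the stated condition.
\end{proof}

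\begin{question}
Is there a linear description of the Banach spaces $X$ with $c_p(X,d^{q/p})<\infty$ when $p>2$ and $q<p$? Which mixed norm spaces embed coarsely into $\ell_p(L_r)$? The second problem was also raised in~\cite{NS16}, and we do not settle it here.
\end{question}

\section{Proof of Theorem~\ref{thm:stab}}\label{sec:stab}

We shall prove a more precise statement, in which only the quadratic forms are compared.

\begin{theorem}\label{thm:precise}
Let $p\in[2,\infty)$ and $K\ge1$, and let $A,B$ be networks on a finite set $\Omega$ with
\begin{equation}\label{eq:2comp}
\forall\,h:\Omega\to\R,\qquad K^{-1}E_2(B,h)\le E_2(A,h)\le KE_2(B,h).
\end{equation}
Then every $f:\Omega\to L_p$ satisfies
\begin{align}
E_p(R_A,f)&\lesssim_{p,K}E_p(R_B,f)+E_p(A,R_Bf),\label{eq:precise}\\
E_p(B,R_Bf)&\lesssim_pE_p(R_B,f).\label{eq:jump}
\end{align}
\end{theorem}

Theorem~\ref{thm:stab} follows. Indeed, for $p>2$ and $t,t'\in\R$,
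$$
|t-t'|^2=C_p\int_0^\infty\int_0^{2\pi}\big|\cos(\lambda t+\vartheta)-\cos(\lambda t'+\vartheta)\big|^p\,d\vartheta\,\frac{d\lambda}{\lambda^3},
$$
because the inner integral is a constant multiple of $|\sin(\lambda(t-t')/2)|^p$; compare~\cite[Remark~5.10]{MN04}. So~\eqref{eq:pcomp} implies~\eqref{eq:2comp}. Also, \eqref{eq:pcomp} and~\eqref{eq:jump} bound the last term of~\eqref{eq:precise} by a multiple of $E_p(R_B,f)$. The reverse estimate holds by symmetry.

For $p=2$, Theorem~\ref{thm:precise} follows from~\eqref{eq:hilbert} and $L_BR_B^2\le L_BR_B=I-R_B$. Assume therefore that $p>2$, and put $r=p/2>1$. It suffices to treat real-valued $f$. For $g:\Omega\to\R$ and $\f,w:\Omega\to[0,\infty)$ define
$$
\Gamma_Ag(x)\eqdef\sum_{y\in\Omega}A(x,y)\big(g(x)-g(y)\big)^2,
$$
$$
J_A(\f)\eqdef\big\langle\f,(R_A\f)^{r-1}\big\rangle,\qquad H_A(w)\eqdef\|w\|_p^p+E_2\big(A,w^{p/2}\big).
$$

We realize $R_A$ by a killed chain. Take $N\ge1$ that is at least every row sum of $A$, so that $Q=I-L_A/N$ is a symmetric stochastic matrix. Let $(X_t)_{t\ge0}$ be the chain with transition matrix $Q$ and $X_0$ uniform. Let $\zeta$ be an independent geometric variable of mean $N$, that is, $\Pr[\zeta\ge t]=(N/(N+1))^t$ for integers $t\ge0$. Then
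\begin{equation}\label{eq:geom}
\E\big[Q^\zeta\big]=\frac1{N+1}\sum_{t=0}^\infty\Pr[\zeta\ge t]\,Q^t=R_A,\qquad\text{so}\qquad E_p(R_A,f)=\E|f(X_\zeta)-f(X_0)|^p.
\end{equation}
Write $\chi_t=\mathbf 1_{\{\zeta\ge t\}}$, and let $\cF_t$ be generated by $\chi_s$ and $X_{\min\{s,\zeta\}}$ for $s\le t$.

We use Burkholder's inequality~\cite{Bur73}: if $p\ge2$ and $(e_t)_{t\ge1}$ are martingale differences whose partial sums converge in $L_p$, then
\begin{equation}\label{eq:burk}
\E\Big|\sum_te_t\Big|^p\asymp_p\E\Big(\sum_t\E\big[e_t^2\,\big|\,\cF_{t-1}\big]\Big)^{p/2}+\sum_t\E|e_t|^p .
\end{equation}
The first term on the right is evaluated by the next lemma, an analogue of Wolff's inequality in nonlinear potential theory~\cite{HW83}.

\begin{lemma}\label{lem:wolff}
For $\f:\Omega\to[0,\infty)$, put $\f_t=\chi_t\f(X_t)/(N+1)$ and $U=\sum_{t\ge0}\f_t$. Then $\E U^r\asymp_rJ_A(\f)$.
\end{lemma}

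\begin{proof}
All moments of $U$ are finite. By~\eqref{eq:geom} and stationarity,
$$
V_t\eqdef\E\Big[\sum_{s\ge t}\f_s\,\Big|\,\cF_t\Big]=\chi_tR_A\f(X_t)\qquad\text{and}\qquad J_A(\f)=\E\sum_t\f_tV_t^{r-1}.
$$
Since $V_t\le\E[U|\cF_t]$, the inequalities of H\"older and Doob give
$$
J_A(\f)\le\E\big[U\sup_tV_t^{r-1}\big]\lesssim_r\E U^r .
$$
Conversely, $U^r\le r\sum_t\f_t(\sum_{s\ge t}\f_s)^{r-1}$. If $r\le2$, the conditional Jensen inequality yields $\E U^r\le rJ_A(\f)$. If $r>2$, put $U_t=\sum_{s\le t}\f_s$. Then
$$
U^r\le r\sum_t\f_tU_t^{r-1}\le r(r-1)\sum_s\f_sU_s^{r-2}\sum_{t\ge s}\f_t .
$$
Take expectations, and apply H\"older's inequality together with $\sum_s\f_sU_s^{r-1}\le U^r$. This gives
$$
\E U^r\le r(r-1)\,\E\sum_s\f_sU_s^{r-2}V_s\le r(r-1)\big(\E U^r\big)^{\frac{r-2}{r-1}}J_A(\f)^{\frac1{r-1}},
$$
as required.
\end{proof}

\begin{lemma}\label{lem:disp}
For every network $A$ and all $f,g:\Omega\to\R$,
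\begin{gather}
E_p(R_A,g)\lesssim_pE_p(A,g)+J_A(\Gamma_Ag),\label{eq:upper}\\
\|f-R_Af\|_p^p+E_p(A,R_Af)+J_A(\Gamma_AR_Af)\lesssim_pE_p(R_A,f).\label{eq:lower}
\end{gather}
\end{lemma}

\begin{proof}
For~\eqref{eq:upper} we use the forward-backward decomposition of Lyons and Zheng~\cite{LZ88}, as in~\cite{NPSS06}. The martingale differences $e_t=\chi_t(g(X_t)-Qg(X_{t-1}))$, $t\ge1$, satisfy
$$
\E\big[e_t^2\,\big|\,\cF_{t-1}\big]\le\frac{\chi_{t-1}\Gamma_Ag(X_{t-1})}{N+1}\qquad\text{and}\qquad\E|e_t|^p\le\Pr[\zeta\ge t]\,\frac{2^p}NE_p(A,g).
$$
Since $\sum_{t\ge1}\Pr[\zeta\ge t]=N$, it follows from~\eqref{eq:burk} and Lemma~\ref{lem:wolff} that $m=\sum_te_t$ satisfies
$$
\E|m|^p\lesssim_pJ_A(\Gamma_Ag)+E_p(A,g).
$$
Given $\zeta$, the path $(X_0,\ldots,X_\zeta)$ has the same law as its reversal. Hence $m'=\sum_{t=1}^\zeta(g(X_{t-1})-Qg(X_t))$ has the same law as $m$. The difference telescopes:
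$$
m-m'=(g+Qg)(X_\zeta)-(g+Qg)(X_0).
$$
Thus $E_p(R_A,g+Qg)\lesssim_pJ_A(\Gamma_Ag)+E_p(A,g)$. As $N\to\infty$ we have $Qg\to g$, and~\eqref{eq:upper} follows.

For~\eqref{eq:lower} put $g=R_Af$. Jensen's inequality gives $\|f-g\|_p^p\le E_p(R_A,f)$. Since $(N+1)g=f+NQg$, the process
$$
m_t=\chi_tg(X_t)+(1-\chi_t)f(X_\zeta)
$$
is a bounded martingale. It starts at $g(X_0)$ and ends at $f(X_\zeta)$, so $\E|m_\infty-m_0|^p\le2^pE_p(R_A,f)$. Counting only the steps at which the chain survives, we get
$$
\E\big[(m_{t+1}-m_t)^2\,\big|\,\cF_t\big]\ge\frac{\chi_t\Gamma_Ag(X_t)}{N+1}\qquad\text{and}\qquad\sum_{t\ge0}\E|m_{t+1}-m_t|^p\ge E_p(A,g).
$$
Now apply~\eqref{eq:burk} and Lemma~\ref{lem:wolff}.
\end{proof}

The next lemma describes $J_A$ by means of weights. The network enters this description only through its quadratic form.

\begin{lemma}\label{lem:weights}
For all $\f,w:\Omega\to[0,\infty)$,
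$$
\langle\f,w^{p-2}\rangle\le J_A(\f)+H_A(w)\qquad\text{and}\qquad H_A\big(\sqrt{R_A\f}\big)\lesssim_pJ_A(\f).
$$
\end{lemma}

\begin{proof}
We use the identity
$$
\langle L_Ah_1,h_2\rangle=\frac1{2|\Omega|}\sum_{x,y}A(x,y)\big(h_1(x)-h_1(y)\big)\big(h_2(x)-h_2(y)\big).
$$
Fix $\e>0$ and let $V=R_A\f+\e$, so that $\f\le(I+L_A)V$. Pointwise we have $w^{p-2}\le V^{r-1}+w^p/V$. Picone's inequality $(s-t)(\alpha^2/s-\beta^2/t)\le(\alpha-\beta)^2$, valid for $s,t>0$, gives
$$
\langle\f,w^p/V\rangle\le\big\langle(I+L_A)V,w^p/V\big\rangle\le\|w\|_p^p+\tfrac12E_2\big(A,w^{p/2}\big).
$$
Letting $\e\to0$ proves the first assertion. Next let $V=R_A\f$, so that
$$
J_A(\f)=\|V\|_r^r+\langle L_AV,V^{r-1}\rangle .
$$
The second assertion follows from the Stroock--Varopoulos inequality
$$
(s-t)(s^{r-1}-t^{r-1})\ge\frac{4(r-1)}{r^2}\big(s^{r/2}-t^{r/2}\big)^2\qquad(s,t\ge0),
$$
which is Cauchy--Schwarz applied to $\int_t^s\tau^{r/2-1}d\tau$.
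\end{proof}

The key step is to transfer a weighted quadratic energy from one network to the other.

\begin{lemma}\label{lem:transfer}
If~\eqref{eq:2comp} holds, then all $g:\Omega\to\R$ and $w:\Omega\to[0,\infty)$ satisfy
$$
\langle\Gamma_Ag,w^{p-2}\rangle\lesssim_{p,K}\langle\Gamma_Bg,w^{p-2}\rangle+E_2\big(B,w^{p/2}\big)+E_p(A,g).
$$
\end{lemma}

\begin{proof}
Let $\eta(s)=\max\{1-|s|,0\}$. For $t\in\R$ and $v>0$ define $\Phi(t,v)\in L_2(\R)$ by
$$
\Phi(t,v)(s)\eqdef v^{\frac{p-1}2}\,\eta\Big(\frac{s-t}v\Big).
$$
We extend $\Phi$ continuously by $\Phi(t,0)=0$. By scaling, each partial derivative of $\Phi$ has $L_2(\R)$ norm equal to $v^{p/2-1}$ times a constant depending only on $p$. Therefore
\begin{equation}\label{eq:tent1}
\|\Phi(t,v)-\Phi(t',v)\|_2\lesssim v^{\frac p2-1}|t-t'|,\qquad\|\Phi(t,v)-\Phi(t,v')\|_2\lesssim_p\big|v^{\frac p2}-(v')^{\frac p2}\big| .
\end{equation}
If $\tau\in[0,1]$, then $\eta(s)-\eta(s-\tau)=\min\{1+s,\tau\}$ for $s\in[-1,0]$, so $\|\eta-\eta(\cdot-\tau)\|_2^2\ge\tau^2/3$. By considering separately the cases $|t-t'|\le v$ and $|t-t'|>v$, we obtain
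\begin{equation}\label{eq:tent2}
v^{p-2}|t-t'|^2\le3\|\Phi(t,v)-\Phi(t',v)\|_2^2+|t-t'|^p .
\end{equation}
Define $\Psi:\Omega\to L_2(\R)$ by $\Psi(x)=\Phi(g(x),w(x))$. By~\eqref{eq:tent1} and~\eqref{eq:tent2}, for all $x,y\in\Omega$,
\begin{align*}
w(x)^{p-2}|g(x)-g(y)|^2&\lesssim_p\|\Psi(x)-\Psi(y)\|_2^2+\big|w(x)^{\frac p2}-w(y)^{\frac p2}\big|^2+|g(x)-g(y)|^p,\\
\|\Psi(x)-\Psi(y)\|_2^2&\lesssim_pw(x)^{p-2}|g(x)-g(y)|^2+\big|w(x)^{\frac p2}-w(y)^{\frac p2}\big|^2 .
\end{align*}
Sum the first inequality against $A$. Use~\eqref{eq:2comp} to replace $E_2(A,\Psi)+E_2(A,w^{p/2})$ by the same expression for $B$. Then bound $E_2(B,\Psi)$ by summing the second inequality against $B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:precise}]
The estimate~\eqref{eq:jump} is contained in~\eqref{eq:lower}. To prove~\eqref{eq:precise}, put
$$
g=R_Bf,\qquad\f=\Gamma_Ag,\qquad J=J_A(\f),\qquad w=\sqrt{\e R_A\f},
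$$
where $\e>0$ will be chosen shortly. Then $\langle\f,w^{p-2}\rangle=\e^{r-1}J$. By~\eqref{eq:2comp} and Lemma~\ref{lem:weights} we also have $H_B(w)\le KH_A(w)\lesssim_{p,K}\e^rJ$. Apply Lemma~\ref{lem:transfer}, then Lemma~\ref{lem:weights} for the network $B$, and then~\eqref{eq:lower} for the network $B$:
$$
\e^{r-1}J\lesssim_{p,K}J_B(\Gamma_Bg)+H_B(w)+E_p(A,g)\lesssim_{p,K}E_p(R_B,f)+\e^rJ+E_p(A,g).
$$
If $\e$ is small enough in terms of $p$ and $K$, the term $\e^rJ$ is absorbed by the left side. Hence $J\lesssim_{p,K}E_p(R_B,f)+E_p(A,g)$. Finally, since $R_A$ is symmetric and stochastic,
$$
E_p(R_A,f)\lesssim_p\|f-g\|_p^p+E_p(R_A,g)\lesssim_pE_p(R_B,f)+E_p(A,g)+J,
$$
where the last step uses~\eqref{eq:lower} for $B$ and~\eqref{eq:upper} for $A$.
\end{proof}

We record one more way to bound the last term of~\eqref{eq:precise}.

\begin{lemma}\label{lem:dyadic}
If $p\ge2$ and~\eqref{eq:2comp} holds, then every $f:\Omega\to L_p$ satisfies
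$$
E_p(A,R_Bf)^{\frac1p}\lesssim_K\sum_{k=0}^\infty2^{-\frac kp}E_p(R_{2^kB},f)^{\frac1p}.
$$
\end{lemma}

\begin{proof}
Let $T>0$. For a scalar function $h$, the spectral theorem gives
$$
E_2(A,R_{TB}h)\le2K\langle L_BR_{TB}^2h,h\rangle\le\frac KT\|h\|_2^2 .
$$
Also $|R_{TB}h(x)-R_{TB}h(y)|\le2\|h\|_\infty$. By the Riesz--Thorin theorem,
$$
E_p(A,R_{TB}h)\le\frac{2^pK}T\|h\|_p^p,
$$
and this extends to $L_p$-valued $h$ by integration. In particular $E_p(A,R_{TB}f)\to0$ as $T\to\infty$. Now note that
$$
R_{TB}f-R_{2TB}f=R_{2TB}(f-R_{TB}f)\qquad\text{and}\qquad\|f-R_{TB}f\|_p^p\le E_p(R_{TB},f).
$$
Sum over $T=1,2,4,\ldots$, using that $E_p(A,\cdot)^{1/p}$ is a seminorm.
\end{proof}

\section{Nonembeddability of powers}\label{sec:non}

Fix a separable metric space $M$ and $q\in[1,\infty)$. For a network $a$ on a finite set $S\subseteq M$, write
$$
\mu(a)\eqdef\frac1{|S|}\sum_{u,v\in S}a(u,v)\,d(u,v)^q .
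$$
The first part of the next lemma is the usual duality between distortion and Poincar\'e inequalities~\cite{LLR95}.

\begin{lemma}\label{lem:dual}
Let $\sigma\in[2,\infty)$ and $D\ge1$. If $c_\sigma(M,d^{q/\sigma})^\sigma>D$, then there are networks $a_0,b_0$ on a finite set $S\subseteq M$ with
\begin{equation}\label{eq:dual0}
E_\sigma(a_0,\cdot)\le E_\sigma(b_0,\cdot)\qquad\text{and}\qquad\mu(a_0)=D\mu(b_0)>0 .
\end{equation}
If $c_\sigma(M,d^{q/\sigma})^\sigma>2D$, then there are networks $a,b$ on a finite set $S\subseteq M$ with
\begin{equation}\label{eq:dual}
b\le a\le3Db\ \text{ entrywise},\qquad E_\sigma(a,\cdot)\le2E_\sigma(b,\cdot),\qquad\mu(a)=(D+1)\mu(b)>0 .
\end{equation}
In both cases we may assume that all row sums of the networks are at most $1$.
\end{lemma}

\begin{proof}
An ultrapower of $L_\sigma$ is an $L_\sigma(\nu)$ space~\cite{Hei80}, and its separable subspaces embed isometrically into $L_\sigma$. Hence some finite $S\subseteq M$ has $c_\sigma(S,d^{q/\sigma})^\sigma>D$. Work in the space of symmetric functions on $S\times S$ that vanish on the diagonal. The functions $(u,v)\mapsto\|f(u)-f(v)\|_\sigma^\sigma$, where $f:S\to L_\sigma$, form a closed convex cone. This cone misses the compact convex set $\{\psi:\ d^q\le\psi\le Dd^q\}$. So some symmetric $\lambda$ pairs nonpositively with the cone and positively with this set.

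Let $a_0$ and $b_0$ be the positive and negative parts of $\lambda$. Then $E_\sigma(a_0,\cdot)\le E_\sigma(b_0,\cdot)$. Testing with $\psi=d^q$ where $\lambda>0$ and $\psi=Dd^q$ elsewhere gives $\mu(a_0)>D\mu(b_0)$. Also $b_0\ne0$, since otherwise $a_0=0$. Scaling $a_0$ down yields~\eqref{eq:dual0}.

For~\eqref{eq:dual}, apply this with $2D$ in place of $D$, and put $b=b_0+a_0/(2D)$ and $a=b+a_0$. The row sums are normalized by multiplying both networks by the same constant.
\end{proof}

Let $a$ be a network on $S$ with row sums at most $1$. For $N\in\N$ put $n=N^3$. Define a network $a^{[N]}$ on $S^n$ by
$$
a^{[N]}(x,y)\eqdef\frac Nn\,a(x_j,y_j)\quad\text{if $x$ and $y$ differ in the $j$th coordinate only,}
$$
and $a^{[N]}(x,y)=0$ for all other pairs. Any inequality $E_\sigma(a,\cdot)\le KE_\sigma(b,\cdot)$ passes to $a^{[N]}$ and $b^{[N]}$, by applying it in each coordinate with the others fixed.

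We have $L_{a^{[N]}}=N(I-Q)$, where $Q$ picks a uniformly random coordinate and moves it according to the stochastic matrix $I-L_a$. For $T\in\N$, let $(X_t)$ be the stationary chain of $Q$, and let $\zeta$ be an independent geometric variable of mean $TN$. By~\eqref{eq:geom}, $(X_0,X_\zeta)$ is a stationary step of $R_{Ta^{[N]}}$. Put
$$
\delta_N(x,y)\eqdef\frac1N\sum_{j=1}^nd(x_j,y_j)^q,\qquad W_N(a,T)\eqdef\frac{\delta_N(X_0,X_\zeta)}T,\qquad\Delta\eqdef\operatorname{diam}(S)^q .
$$
Below, $\xi$ denotes an exponential random variable of mean one.

\begin{lemma}\label{lem:lln}
For $\beta>0$ we have $\E W_N(a,T)^\beta\lesssim_\beta\Delta^\beta$. For fixed $T$, the variables $W_N(a,T)$ converge to $\mu(a)\xi$ as $N\to\infty$, in distribution and with all moments.
\end{lemma}

\begin{proof}
At most $\zeta$ coordinates move, so $W_N(a,T)\le\Delta\zeta/(TN)$, which gives the moment bound. Some coordinate is picked twice with probability at most $\E\zeta^2/n\lesssim T^2/N$. Given $\zeta$, and given that this does not happen, $TN\cdot W_N(a,T)$ is a sum of $\zeta$ independent identically distributed variables in $[0,\Delta]$ with mean $\mu(a)$. Since $\zeta/(TN)$ converges to $\xi$ in distribution, the law of large numbers finishes the proof.
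\end{proof}

\begin{proposition}\label{prop:moduli}
Let $Z$ be a $q$-power of $M$, let $p\in[2,\infty)$, and let $F:Z\to L_p$ have moduli $\rho,\omega$. Fix $s>0$ and $D\ge1$. If $c_p(M,d^{q/p})^p>2D$, then
\begin{equation}\label{eq:I}
\rho\big(D^{\frac1q}s\big)\lesssim_p\omega(s).
\end{equation}
If $c_2(M,d^{q/2})^2>2D$, then
\begin{equation}\label{eq:II}
\rho\big(D^{\frac1q}s\big)\lesssim_pD^{\frac1p}\omega(s)\qquad\text{and}\qquad\rho\big(D^{\frac1q}s\big)\lesssim_p\sum_{k=0}^\infty2^{-\frac kp}\,\omega\big(2^{\frac kq}s\big).
\end{equation}
\end{proposition}

\begin{proof}
For $t>0$, any $x,y\in Z$ can be joined by at most $1+d(x,y)^q/t^q$ steps of length at most $t$. If $Z=\ell_q(M)$, subdivide the segment from $x$ to $y$. If $Z=L_q(M)$, replace $x$ by $y$ on successive intervals, over each of which $\int d(x(\tau),y(\tau))^qd\tau\le t^q$. Consequently,
\begin{equation}\label{eq:chain}
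\|F(x)-F(y)\|_p\le\Big(1+\frac{d(x,y)^q}{t^q}\Big)\omega(t).
\end{equation}

Take $a,b$ as in~\eqref{eq:dual}, with $\sigma=p$ in the first case and $\sigma=2$ in the second. Put $A=a^{[N]}$ and $B=b^{[N]}$, so that $E_\sigma(B,\cdot)\le E_\sigma(A,\cdot)\le2E_\sigma(B,\cdot)$. Choose $\iota:S^n\to Z$ with
$$
d\big(\iota(x),\iota(y)\big)^q=\frac{s^q}{\mu(b)}\,\delta_N(x,y),
$$
and let $f_N=F\circ\iota$. By Lemma~\ref{lem:lln},
\begin{equation}\label{eq:far}
\liminf_{N\to\infty}E_p(R_A,f_N)\ge\rho\big(D^{\frac1q}s\big)^p\,\Pr\big[(D+1)\xi>D\big]\ge\frac1e\,\rho\big(D^{\frac1q}s\big)^p .
\end{equation}
By~\eqref{eq:chain} with $t=T^{1/q}s$, for every $T\in\N$,
\begin{equation}\label{eq:near}
E_p(R_{TB},f_N)\le\omega\big(T^{\frac1q}s\big)^p\,\E\Big(1+\frac{W_N(b,T)}{\mu(b)}\Big)^p .
\end{equation}
The expectation in~\eqref{eq:near} is bounded uniformly in $N$ and $T$. For each fixed $T$ it tends to $\E(1+\xi)^p$, which depends only on $p$.

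In the first case, Theorem~\ref{thm:stab} gives $E_p(R_A,f_N)\lesssim_pE_p(R_B,f_N)$. Together with~\eqref{eq:far} and~\eqref{eq:near}, this proves~\eqref{eq:I}.

In the second case we use~\eqref{eq:precise}. Since $A\le3DB$ entrywise, \eqref{eq:jump} gives
$$
E_p(A,R_Bf_N)\lesssim_pD\,E_p(R_B,f_N),
$$
and the first estimate in~\eqref{eq:II} follows. For the second estimate we may assume that the series converges. Bound $E_p(A,R_Bf_N)$ by Lemma~\ref{lem:dyadic} and~\eqref{eq:near}, and let $N\to\infty$ by dominated convergence.
\end{proof}

\begin{proof}[Proof that (1) and (2) each imply (3) in Theorem~\ref{thm:main}]
If $c_p(M,d^{q/p})=\infty$, then~\eqref{eq:I} holds for all $D$ and $s$. Hence
$$
\sup_{t>0}\rho(t)\lesssim_p\inf_{s>0}\omega(s).
$$
So $\rho$ is bounded, and it vanishes identically if $\omega(s)\to0$ as $s\to0$. Thus $F$ is neither a coarse nor a uniform embedding.
\end{proof}

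\begin{proof}[Proof of part (2) of Theorem~\ref{thm:snow}]
Now~\eqref{eq:II} holds for all $D$ and $s$. Its first estimate, with $s=1$ and $D=t^q$, is the first assertion of~\eqref{eq:moduli}. Suppose that the integral in~\eqref{eq:moduli} is finite. As $\omega$ is nondecreasing, the series in~\eqref{eq:II} then converges for $s=1$, so $\rho$ is bounded. If moreover $\omega(s)\to0$ as $s\to0$, then the series tends to $0$ as $s\to0$ by dominated convergence, so $\rho\equiv0$. Thus $F$ is neither a coarse nor a uniform embedding. Finally, moduli proportional to $t^\theta$ satisfy~\eqref{eq:moduli} only if $\theta=q/p$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem~\ref{thm:pyth}]
Here $q=2$. The sequence $c_p(\ell_2^n(M))$ is nondecreasing, and we may assume that its limit is finite. Let $C$ be any larger number. For every finite $S\subseteq M$ and every $N$ there is $f_N:S^n\to L_p$ with
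$$
\delta_N(x,y)^{\frac12}\le\|f_N(x)-f_N(y)\|_p\le C\,\delta_N(x,y)^{\frac12}.
$$

Suppose that $p\le2$ and $1\le D<c_2(M)^2$. Take $a_0,b_0$ as in~\eqref{eq:dual0} with $\sigma=2$. By Schoenberg's theorem~\cite{Sch38}, $(L_p,\|x-y\|_p^{p/2})$ is isometric to a subset of Hilbert space. So~\eqref{eq:hilbert} with $K=1$, applied to $a_0^{[N]}$ and $b_0^{[N]}$, gives
$$
\E W_N(a_0,1)^{\frac p2}\le C^p\,\E W_N(b_0,1)^{\frac p2}.
$$
By Lemma~\ref{lem:lln}, $D\le C^2$. Hence $c_2(M)\le C$.

Suppose next that $p>2$ and $2\le2D<c_2(M)^2$. Take $a,b$ as in~\eqref{eq:dual} with $\sigma=2$, and put $A=a^{[N]}$ and $B=b^{[N]}$. Let $x,y\in S^n$ differ in the $j$th coordinate only. Run the chain of $B$ from $x$ and from $y$, using the same lifetime, the same choices of coordinates, and the same moves in all coordinates other than $j$. The two endpoints differ in at most one coordinate, so
$$
\|R_Bf_N(x)-R_Bf_N(y)\|_p\le C\sqrt{\Delta/N}.
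$$
The row sums of $A$ are at most $N$, so $E_p(A,R_Bf_N)\le NC^p(\Delta/N)^{p/2}$. This tends to $0$ as $N\to\infty$, because $p>2$. Now~\eqref{eq:precise} and Lemma~\ref{lem:lln} give $\mu(a)^{p/2}\lesssim_pC^p\mu(b)^{p/2}$, that is, $D\lesssim_pC^2$. Hence $c_2(M)\lesssim_pC$.
\end{proof}

\section{Embeddings}\label{sec:emb}

It remains to supply the embeddings, all of which are standard. Suppose that $f:M\to L_p$ satisfies $d(u,v)^{q/p}\le\|f(u)-f(v)\|_p\le D\,d(u,v)^{q/p}$. After a translation, $f(o)=0$, where $o=0$ if $Z=\ell_q(M)$. Composition with $f$ maps $L_q(M)$ into $L_p((0,\infty);L_p)$, and it maps $\ell_q(M)$ into $\ell_p(L_p)$. Both targets are isometric to $L_p$, and
$$
\forall\,x,y\in Z,\qquad d(x,y)^q\le\|f\circ x-f\circ y\|^p\le D^p\,d(x,y)^q .
$$
Since $Z$ contains $M$ isometrically, it follows that
\begin{equation}\label{eq:coordinatewise}
c_p\big(Z,d^{q/p}\big)=c_p\big(M,d^{q/p}\big).
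\end{equation}
An embedding whose moduli are proportional to $t^{q/p}$ is both coarse and uniform. This completes the proof of Theorem~\ref{thm:main}.

The space $L_2$ embeds isometrically into $L_p$ for every $p\in[1,\infty)$. So~\eqref{eq:coordinatewise} with both exponents equal to $2$ gives $c_p(\ell_2^n(M))\le c_2(M)$. This completes the proof of Theorem~\ref{thm:pyth}.

We end with part (1) of Theorem~\ref{thm:snow}. If $c_2(M,d^{q/2})<\infty$, then $c_2(Z,d^{q/2})<\infty$ by~\eqref{eq:coordinatewise}. For $\beta\in(0,1]$ the space $(L_2,\|x-y\|_2^\beta)$ embeds isometrically into $L_2$~\cite{Sch38}. Therefore $c_p(Z,d^\theta)<\infty$ for all $\theta\le q/2$.

Conversely, $L_p$ has Enflo type $2$ when $p\ge2$~\cite{NS02}. That is, every $g:\F_2^n\to L_p$ satisfies
$$
\E\|g(x+e_1+\cdots+e_n)-g(x)\|_p^2\lesssim_p\sum_{j=1}^n\E\|g(x+e_j)-g(x)\|_p^2,
$$
where $x$ is uniform in $\F_2^n$ and $e_1,\ldots,e_n$ is the standard basis. Apply this to a copy of $\ell_q^n(\{u,v\})$ in $Z$, for distinct $u,v\in M$. We get $n^{2\theta/q}\lesssim_pn\,c_p(Z,d^\theta)^2$ for every $n$. So $c_p(Z,d^\theta)<\infty$ forces $\theta\le q/2$.\qed

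\begin{thebibliography}{99}

\bibitem{AMM85} I.~Aharoni, B.~Maurey and B.~S. Mityagin. Uniform embeddings of metric spaces and of Banach spaces into Hilbert spaces. \emph{Israel J. Math.} 52 (1985).

\bibitem{AJP10} A.~Andoni, T.~S. Jayram and M.~P\u{a}tra\c{s}cu. Lower bounds for edit distance and product metrics via Poincar\'e-type inequalities. In \emph{Proceedings of SODA}, 2010.

\bibitem{AKR18} A.~Andoni, R.~Krauthgamer and I.~Razenshteyn. Sketching and embedding are equivalent for norms. \emph{SIAM J. Comput.} 47 (2018).

\bibitem{Bal92} K.~Ball. Markov chains, Riesz transforms and Lipschitz maps. \emph{Geom. Funct. Anal.} 2 (1992).

\bibitem{BL00} Y.~Benyamini and J.~Lindenstrauss. \emph{Geometric nonlinear functional analysis, Vol.~1}. American Mathematical Society, 2000.

\bibitem{Bur73} D.~L. Burkholder. Distribution function inequalities for martingales. \emph{Ann. Probab.} 1 (1973).

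\bibitem{DT26} J.~Deng and G.~Tian. Higher-order derivatives and their applications to diffeomorphism groups. arXiv:2610.40062, 2026.

\bibitem{EG26} A.~Eskenazis and M.~Gordin. Metric reverse Kwapie\'n--Sch\"utt inequalities. arXiv:2612.16899, 2026.

\bibitem{HW83} L.~I. Hedberg and T.~H. Wolff. Thin sets in nonlinear potential theory. \emph{Ann. Inst. Fourier} 33 (1983).

\bibitem{Hei80} S.~Heinrich. Ultraproducts in Banach space theory. \emph{J. Reine Angew. Math.} 313 (1980).

\bibitem{JR06} W.~B. Johnson and N.~L. Randrianarivony. $\ell_p$ ($p>2$) does not coarsely embed into a Hilbert space. \emph{Proc. Amer. Math. Soc.} 134 (2006).

\bibitem{Kal85} N.~J. Kalton. Banach spaces embedding into $L_0$. \emph{Israel J. Math.} 52 (1985).

\bibitem{KS89} S.~Kwapie\'n and C.~Sch\"utt. Some combinatorial and probabilistic inequalities and their application to Banach space theory. II. \emph{Studia Math.} 95 (1989).

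\bibitem{LLR95} N.~Linial, E.~London and Y.~Rabinovich. The geometry of graphs and some of its algorithmic applications. \emph{Combinatorica} 15 (1995).

\bibitem{LWZ26} S.~Luo, Y.~Wang and D.~Zhou. Talagrand type and the metric Kwapie\'n--Sch\"utt inequality in noncommutative $L_1$ spaces. arXiv:2610.03407, 2026.

\bibitem{LZ88} T.~J. Lyons and W.~A. Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. \emph{Ast\'erisque} 157--158 (1988).

\bibitem{MN04} M.~Mendel and A.~Naor. Euclidean quotients of finite metric spaces. \emph{Adv. Math.} 189 (2004).

\bibitem{MN08} M.~Mendel and A.~Naor. Metric cotype. \emph{Ann. of Math.} 168 (2008).

\bibitem{Nao16} A.~Naor. Discrete Riesz transforms and sharp metric $X_p$ inequalities. \emph{Ann. of Math.} 184 (2016).

\bibitem{NPSS06} A.~Naor, Y.~Peres, O.~Schramm and S.~Sheffield. Markov chains in smooth Banach spaces and Gromov-hyperbolic metric spaces. \emph{Duke Math. J.} 134 (2006).

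\bibitem{NS02} A.~Naor and G.~Schechtman. Remarks on non linear type and Pisier's inequality. \emph{J. Reine Angew. Math.} 552 (2002).

\bibitem{NS16} A.~Naor and G.~Schechtman. Pythagorean powers of hypercubes. \emph{Ann. Inst. Fourier} 66 (2016); arXiv:1501.05213.

\bibitem{Ran06} N.~L. Randrianarivony. Characterization of quasi-Banach spaces which coarsely embed into a Hilbert space. \emph{Proc. Amer. Math. Soc.} 134 (2006).

\bibitem{Sch38} I.~J. Schoenberg. Metric spaces and positive definite functions. \emph{Trans. Amer. Math. Soc.} 44 (1938).

\end{thebibliography}

\end{document}
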